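\documentclass[11pt,leqno]{amsart}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ass}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\es}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\io}{\int_\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\BMO}{\mathrm{BMO}}

\title[Sharp uniqueness thresholds for non-Newtonian fluids]{Sharp uniqueness thresholds for non-Newtonian fluids with perfect slip or no-slip boundary conditions}
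\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35A02, 35Q35, 76A05, 76D03}

\begin{document}

\begin{abstract}
We determine the exponents $p>2d/(d+2)$ for which incompressible power law flows are unique in the energy class. The fluid fills a smooth bounded domain in dimension $d=2$ or $3$ and is driven by a force $\diver F$ with $F\in L^{p'}$. For the stress $(1+|Du|^2)^{(p-2)/2}Du$, Leray--Hopf solutions are unique for all data if and only if $p\ge(d+2)/2$. In three dimensions the threshold is therefore Ladyzhenskaya's exponent $5/2$, and not the scaling exponent $11/5$. For the stress $|Du|^{p-2}Du$ they are unique for all data if and only if $d=2$ and $2\le p\le4$. In the degenerate shear thickening counterexamples, one solution has a strain rate of order $|\log|x||^{1+\eps}$ at most. Hence a $\BMO$ bound on the strain rate, which implies uniqueness, cannot be replaced by bounds in all $L^q$ with $q<\infty$.
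\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the motion of an incompressible non-Newtonian fluid in a smooth bounded domain $\Omega\subset\R^d$, $d\in\{2,3\}$. In $Q_T=(0,T)\times\Omega$ the velocity $u$ and the pressure $\pi$ satisfy
\begin{equation}\label{sys}
\begin{aligned}
\partial_tu+\diver(u\otimes u)-\diver\es(Du)+\nabla\pi&=-\diver F,\\
\diver u&=0,\qquad u(0)=u_0.
\end{aligned}
\end{equation}
On $\partial\Omega$, with outer normal $n$, we impose either perfect slip or no-slip:
\begin{equation}\label{bc}
u\cdot n=0\ \text{ and }\ [(\es(Du)-F)n]_{\mathrm{tan}}=0,\qquad\text{or}\qquad u=0.
\end{equation}
The matrix field $F$ is given, and $Du=\frac12(\nabla u+\nabla u^\top)$ is the strain rate. The stress obeys one of the two standard power laws
\begin{equation}\label{law}
\es(A)=(\delta+|A|^2)^{\frac{p-2}2}A,\qquad\delta\in\{0,1\}.
\end{equation}
The fluid is shear thinning for $p<2$ and shear thickening for $p>2$. The law is called degenerate if $\delta=0$.

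Our goal is to decide when the data determine the flow. We take the natural data of the energy method, $u_0\in L^2(\Omega)$ and $F\in L^{p'}(Q_T)$. Two consequences of our results concern the range $p\ge\frac{3d+2}{d+2}$, where every weak solution satisfies the energy equality and scaling suggests that the problem is well posed.

\begin{corollary}\label{cor1}
Let $d=3$, $\delta=1$ and $\frac{11}5\le p<\frac52$. For some $F\in L^{p'}(Q_T)$ there are two different weak solutions which start from rest and satisfy the energy equality.
\end{corollary}

\begin{corollary}\label{cor2}
Let $\es(A)=|A|A$, which is Smagorinsky's law without molecular viscosity. If $d=2$, weak solutions are unique for all data. If $d=3$, they are not.
\end{corollary}

Let us recall what is known. Ladyzhenskaya \cite{Lad} proposed nonlinear viscosities in order to obtain a globally well posed model of fluid motion. Her work and that of Lions \cite{Lio} give existence for $p\ge\frac{3d+2}{d+2}$. They give uniqueness for $p\ge\frac{d+2}2$, provided the viscosity is bounded from below. Existence was later extended to all $p>\frac{2d}{d+2}$, see \cite{DRW,BGMS,BDS}. For $d=3$, uniqueness was extended to $p>\frac{11}5$ in \cite{BEKP} and to $p=\frac{11}5$ in \cite{BKP}, under additional assumptions on the initial value and on the time regularity of the force. These uniqueness proofs use the inequality $(\es(A)-\es(B)):(A-B)\ge c|A-B|^2$, which fails for degenerate shear thickening laws.

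Another route to uniqueness goes through gradient estimates. For steady planar flows, Diening, Kaplick\'y and Schwarzacher \cite{DKS} proved interior $\BMO$ and H\"older estimates in terms of $F$. M\'acha and Schwarzacher \cite{MS} carried such estimates up to a perfectly slipping boundary and pointed to their use for unsteady flows. Their paper is our starting point. By Yudovich's argument \cite{Yud}, a $\BMO$ bound on $Du$ implies uniqueness. One would like to know for which fluids such a bound can be dispensed with, and whether $L^q$ estimates would do instead.

On the negative side, Burczak, Modena and Sz\'ekelyhidi \cite{BMS} constructed non-unique Leray--Hopf solutions on the torus for $p<\frac{2d}{d+2}$. For $\frac{2d}{d+2}<p<\frac{3d+2}{d+2}$ they obtained non-uniqueness in a larger class of distributional solutions. Albritton, Bru\'e and Colombo \cite{ABC,ABC2} proved non-uniqueness of Leray--Hopf solutions of the forced Navier--Stokes equations, that is, for $d=3$ and $p=2$. They built on the work of Vishik \cite{Vis} and of Jia and \v Sver\'ak \cite{JS}; see also \cite{AC} for fractional dissipation in the plane. These constructions rest on the supercritical scaling of the equations. We know of no earlier counterexample with $p\ge\frac{3d+2}{d+2}$.

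The following theorem answers the question in the whole range of the existence theory.

\begin{theorem}\label{thm:main}
Let $d\in\{2,3\}$, $p>\frac{2d}{d+2}$ and $T>0$, and fix one of the boundary conditions \eqref{bc}. The Leray--Hopf solution of \eqref{sys} is unique for all initial values of finite energy and all $F\in L^{p'}(Q_T)$ if and only if
\[
\delta=1\ \text{ and }\ p\ge\frac{d+2}2,\qquad\text{or}\qquad\delta=0,\ \ d=2\ \text{ and }\ 2\le p\le4.
\]
\end{theorem}

\subsection{Main assumptions}

The following is assumed throughout.

\begin{ass}
The domain $\Omega\subset\R^d$, $d\in\{2,3\}$, is bounded and of class $C^\infty$, and coordinates are chosen so that $0\in\Omega$. The stress is given by \eqref{law} with $p>\frac{2d}{d+2}$.
\end{ass}

A constant factor in \eqref{law} can be removed by rescaling $x$ and $u$. Let $H$ be the $L^2$-closure of the smooth solenoidal fields with compact support in $\Omega$. Let $V$ be the space of solenoidal $\zeta\in W^{1,p}(\Omega;\R^d)$ with $\zeta\cdot n=0$ on $\partial\Omega$ in the case of perfect slip, and with $\zeta=0$ on $\partial\Omega$ in the case of no-slip.

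\begin{definition}
Let $u_0\in H$ and $F\in L^{p'}(Q_T;\R^{d\times d})$. A field $u\in C_w([0,T];H)\cap L^p(0,T;V)$ is a \emph{weak solution} if
\[
\io u(t)\cdot\zeta(t)-\io u_0\cdot\zeta(0)=\int_0^t\!\io u\cdot\partial_t\zeta+\big(u\otimes u-\es(Du)+F\big):\nabla\zeta
\]
for all $t\in[0,T]$ and all $\zeta\in C^1(\overline{Q_T})$ with values in $V$. It is a \emph{Leray--Hopf solution} if in addition, for all $t$,
\begin{equation}\label{energy}
\frac12\|u(t)\|_2^2+\int_0^t\!\io\es(Du):Du\le\frac12\|u_0\|_2^2+\int_0^t\!\io F:\nabla u.
\end{equation}
\end{definition}

Weak solutions belong to $L^{p(d+2)/d}(Q_T)$. If $p\ge\frac{3d+2}{d+2}$, this gives $u\otimes u\in L^{p'}(Q_T)$ and $\partial_tu\in L^{p'}(0,T;V^*)$. Then $u\in C([0,T];H)$, all fields in $L^p(0,T;V)$ are admissible test functions, and \eqref{energy} is an equality.

\subsection{Main results}

We begin with the positive statements.

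\begin{theorem}[Uniqueness]\label{thm:uni}
A weak solution $u$ is the only weak solution with its data in each of the following cases:
\begin{enumerate}
\item[(a)] $d=2$ and $2\le p\le4$;
\item[(b)] $\delta=1$ and $p\ge\frac{d+2}2$;
\item[(c)] $p\ge\frac{3d+2}{d+2}$ and $Du\in L^\infty(0,T;L^1(\Omega)\cap\BMO(\Omega))$.
\end{enumerate}
\end{theorem}

Only (a), for $\delta=0$ and $p>2$, is new. Part (b) is the classical theorem and (c) is Yudovich's argument. The next two theorems show that these conditions are sharp.

\begin{theorem}[Non-uniqueness below Ladyzhenskaya's exponent]\label{thm:non1}
Let $p<\frac{d+2}2$, and let $\delta=1$ if $p>2$. For all sufficiently small $T$ there exist $F\in L^{p'}(Q_T)$ and two different Leray--Hopf solutions $u,u'$ with $u_0=0$. Moreover, $u$ is smooth in $(0,T]\times\overline\Omega$ and satisfies the energy equality.
\end{theorem}

\begin{theorem}[Non-uniqueness for degenerate shear thickening fluids]\label{thm:non2}
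Let $\delta=0$, and let either $d=3$ and $p>2$, or $d=2$ and $p>4$. For every $\eps>0$ the conclusion of Theorem~\ref{thm:non1} holds with
\begin{equation}\label{logbound}
|Du(t,x)|+|F(t,x)|^{\frac1{p-1}}\le C\big(1+|\log|x||\big)^{1+\eps}\qquad\text{in }Q_T.
\end{equation}
In particular, $\nabla u$ and $F$ belong to $L^\infty(0,T;L^q(\Omega))$ for all $q<\infty$.
\end{theorem}

\begin{remark}
The counterexamples need the force. It is continuous for $t>0$, but it oscillates rapidly in space and time. Some roughness of this kind is unavoidable in Corollary~\ref{cor1}, by \cite{BKP}. We prove no non-uniqueness for smooth or vanishing forces.
\end{remark}

\subsection{Technical novelties}

The fields $v\pm w/2$ solve \eqref{sys} with the same force exactly when
\begin{equation}\label{diff}
\partial_tw+\diver(v\otimes w+w\otimes v)+\nabla q=\diver\big[\es(Dv+\tfrac12Dw)-\es(Dv-\tfrac12Dw)\big].
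\end{equation}
Here $v$ is at our disposal. This symmetric ansatz goes back to Golovkin \cite{Gol} and was used again in \cite{DM}. As in \cite{Vis,ABC}, an unstable vortex $v$ with strain rate $1/t$ can make $w$ grow from zero, if the viscosity is not too large. For $p>2$, however, the vortex raises the viscosity to $t^{2-p}$. This confines the direct approach to $p<\frac{3d+2}{d+2}$.

The main new idea is that \emph{a fine structure in the flow changes the viscosity felt by the difference of two solutions}. We concentrate the strain of one solution in thin layers, and let $w$ deform only where that solution moves rigidly. In three dimensions five nested laminations achieve this for all mean strain rates (Lemma~\ref{soft3}). The difference then feels only the viscosity of the fluid at rest. If $\delta=1$, this viscosity is of order one and the vortex may have radius $\sqrt t$. Its dissipation $\int t^{-p+d/2}\,dt$ is finite precisely for $p<\frac{d+2}2$. If $\delta=0$, the vortex may be much smaller, and no restriction on $p$ remains.

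In the plane there is an obstruction, because $D_{11}w\,D_{12}u-D_{12}w\,D_{11}u$ is a sum of Jacobians. This fact yields uniqueness for $2\le p\le4$. For $p>4$, slightly tilted layers overcome it (Lemma~\ref{soft2}).

Laminates with soft modes are familiar from the design of linear elastic composites, see Milton and Cherkaev \cite{MC}. In our problem the moduli cannot be placed freely, since they are functions of a symmetric gradient. Laminates are realized by localized plane waves as in Tartar's framework \cite{Tar,MSv}. A related phenomenon was found in \cite{KR}, where it is shown that $(1+|Du|)^{p-2}$ need not be a Muckenhoupt weight.

Section~\ref{sec:pre} collects the results we quote. In Section~\ref{sec:lam} we show that laminates can turn the bracket in \eqref{diff} into a Newtonian stress with prescribed viscosity. Section~\ref{sec:comp} solves the resulting linear equation in $\Omega$ by comparison with the whole space. The theorems are proved in Section~\ref{sec:fin}.

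\section{Preliminaries}\label{sec:pre}

We write $\M$ for the space of trace-free symmetric $d\times d$ matrices, $a\odot b=\frac12(a\otimes b+b\otimes a)$, and $(\nabla\zeta)_{ik}=\partial_k\zeta_i$. Korn's inequality is used in the form $\|\zeta\|_{W^{1,q}}\le C(\|D\zeta\|_q+\|\zeta\|_1)$ for $1<q<\infty$.

\subsection{The potential of the stress}

On $\M$ we have $\es=\nabla\Phi$ with $\Phi(A)=\frac1p\big((\delta+|A|^2)^{p/2}-\delta\big)$. For $A\in\M$ put
\[
E_A(B)=\Phi(A+B)-\Phi(A)-\es(A):B.
\]
This function of $B$ is convex, and $\nabla E_A(B)=\es(A+B)-\es(A)$. It is well known that, with constants depending only on $p$,
\begin{equation}\label{equiv}
E_A(B)\sim\big(\es(A+B)-\es(A)\big):B\sim(\delta+|A|+|B|)^{p-2}|B|^2.
\end{equation}

\subsection{Existence, compactness and stability}

We use the existence theory in the following form; see \cite{DRW,BDS} for no-slip and \cite{BGMS} for slip conditions.

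\begin{theorem}\label{exist}
Let $F\in L^{p'}(Q_T)$.
\begin{enumerate}
\item[(a)] For every $u_0\in H$ there is a Leray--Hopf solution.
\item[(b)] Let $u_j$ be weak solutions with force $F$ which are bounded in $L^\infty(0,T;H)\cap L^p(0,T;V)$. Then a subsequence converges to a weak solution $u$, in $C_w([0,T];H)$ and weakly in $L^p(0,T;V)$, and $Du_j\to Du$ almost everywhere.
\end{enumerate}
\end{theorem}

Part (b) is the compactness step of these papers. One has $u_j\otimes u_j\to u\otimes u$ in $L^\sigma(Q_T)$ for some $\sigma>1$, and the convergence of $Du_j$ follows by Lipschitz truncation in interior cylinders. The boundary condition plays no role in that step. Part (a) is obtained by applying it to approximations with a truncated convective term. These satisfy the energy equality, which gives \eqref{energy} in the limit.

\begin{lemma}\label{stab}
Let $\tilde u\in C^1([t_0,T]\times\overline\Omega)$ take values in $V$, and define its residual $r(t)\in V^*$ by
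\[
\langle r,\zeta\rangle=\io\partial_t\tilde u\cdot\zeta+\big(\es(D\tilde u)-\tilde u\otimes\tilde u-F\big):\nabla\zeta.
\]
Let $u$ be a Leray--Hopf solution on $(t_0,T)$ with $u(t_0)=\tilde u(t_0)$. Then $z=u-\tilde u$ satisfies
\[
\|z(t)\|_2^2\le2\int_{t_0}^t\|r(s)\|_{V^*}\|z(s)\|_V\exp\Big(2\int_s^t\|D\tilde u\|_\infty\Big)\,ds.
\]
\end{lemma}

\begin{proof}
Combine \eqref{energy}, the weak formulation with $\zeta=\tilde u$, and the definition of $\langle r,z\rangle$. This gives
\[
\frac12\|z(t)\|_2^2+\int_{t_0}^t\!\io\big(\es(Du)-\es(D\tilde u)\big):Dz\le-\int_{t_0}^t\!\io z\otimes z:D\tilde u-\int_{t_0}^t\langle r,z\rangle.
\]
The claim follows from the monotonicity of $\es$ and Gronwall's lemma.
\end{proof}

\subsection{Unstable profiles in the whole space}

Let $\mathbb P$ denote the Leray projection on $\R^d$.

\begin{lemma}\label{profile}
For every $a_0>0$ there are a real solenoidal field $U\in C_c^\infty(\R^d)$, a number $a\in\mathbb C$ with $\re a>a_0$, and a complex solenoidal field $W\in W^{1,2}(\R^d)\setminus\{0\}$ such that
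\begin{equation}\label{eig}
aW-\tfrac12y\cdot\nabla W-\Delta W+\mathbb P(U\cdot\nabla W+W\cdot\nabla U)=0.
\end{equation}
\end{lemma}

\begin{proof}
For $d=3$ this is the self-similar instability theorem of \cite[Section~3]{ABC}. There $U=\beta\bar U$ for a fixed vortex ring $\bar U$ and large $\beta$, and $a/\beta$ is close to an unstable eigenvalue of the Euler equations linearized at $\bar U$.

For $d=2$ we repeat the perturbation argument of that paper. We start from Vishik's theorem \cite{Vis} in the compactly supported form of \cite[Section~2]{ABC}. It provides an integer $\ell\ge2$ and a vortex $\bar U=g(|y|)y^\perp\in C_c^\infty(\R^2)$ with the following property. Let $L^2_\ell$ be the space of functions in $L^2(\R^2)$ which are invariant under rotation by $2\pi/\ell$. For $\omega\in L^2_\ell$ let $W_\omega$ be the solenoidal field with the same symmetry, with $\nabla W_\omega\in L^2$ and $\curl W_\omega=\omega$. Put
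\[
\mathcal A_0\omega=-\bar U\cdot\nabla\omega,\qquad\mathcal K\omega=-W_\omega\cdot\nabla\curl\bar U.
\]
Then $\mathcal A_0+\mathcal K$ has an eigenvalue $z_0$ on $L^2_\ell$ with $\re z_0>0$.

The field $W_\omega$ has mean zero on discs centred at the origin, so $\mathcal K$ is compact. For $h\ge0$ the operator $\mathcal A_h=\mathcal A_0+h(\Delta+\frac12y\cdot\nabla+\frac12)$ generates a contraction semigroup on $L^2_\ell$. Smooth compactly supported functions form a core for $\mathcal A_0$. By the Trotter--Kato theorem the resolvents converge strongly as $h\to0$. Hence
\[
(z-\math A_h)^{-1}\mathcal K\to(z-\mathcal A_0)^{-1}\mathcal K
\]
in norm, locally uniformly in $\re z>0$. The points where $I-(z-\mathcal A_0)^{-1}\mathcal K$ is not invertible are isolated, and $z_0$ is one of them. By Rouch\'e's theorem for operators \cite{GS}, $\mathcal A_h+\mathcal K$ has eigenvalues $z_h\to z_0$.

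Let $\omega$ be an eigenfunction for a small $h>0$, and set $U=\bar U/h$, $a=z_h/h$, $W=W_\omega$. Then the curl of \eqref{eig} holds. Let $\tilde W\in W^{1,2}$ solve
\[
(a-\tfrac12y\cdot\nabla-\Delta)\tilde W=-\mathbb P(U\cdot\nabla W+W\cdot\nabla U).
\]
The functions $\curl\tilde W$ and $\omega$ solve the same resolvent equation in $L^2$, so they agree. Thus $\tilde W-W$ is constant, and it vanishes by symmetry.
\end{proof}

\section{The effective viscosity of laminates}\label{sec:lam}

A \emph{state} is a triple $Y=(A,B,\Sigma)\in\M^3$. Here $A$ stands for the strain rate of one solution, $B$ for the difference of the two strain rates, and $\Sigma$ for the difference of the stresses.

\subsection{Attainable states}

For a unit vector $\xi$ let $\M_\xi=\{a\odot\xi:a\perp\xi\}$. Its orthogonal complement $\M_\xi^\perp$ in $\M$ consists of the matrices which have $\xi$ as an eigenvector. Two states are \emph{compatible} if their difference lies in $\M_\xi\times\M_\xi\times\M_\xi^\perp$ for some $\xi$. For $M>0$ put
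\[
K^0_M=\big\{(A,B,\es(A+B)-\es(A)):|A|,|B|<M\big\}.
\]
Let $K_M^{i+1}$ be the union of all segments with compatible endpoints in $K_M^i$, and let $K_M=\bigcup_iK^i_M$. All states in $K_M$ satisfy $|A|,|B|<M$. Since every symmetric matrix has an eigenvector, we obtain:

\begin{observation}\label{convex}
For fixed $A$ and $B$, the set $\{\Sigma:(A,B,\Sigma)\in K_M\}$ is convex.
\end{observation}

For a matrix field $G$ on a subset of $Q_T$, extended by zero, we denote by $\|G\|_*$ the norm of the functional $\zeta\mapsto\int_{Q_T}G:\nabla\zeta$ on $L^p(0,T;V)$.

\begin{lemma}\label{waves}
Let $Y=(A,B,\Sigma)\in K_M$, let $Q\subset Q_T$ be open, and let $\eps>0$. There are solenoidal fields $\varphi,\psi\in C_c^\infty(Q)$ such that
\[
|A+D\varphi|,\ |B+D\psi|<M,\qquad|\varphi|+|\psi|+|\partial_t\varphi|+|\partial_t\psi|\le\eps,
\]
and such that $G=\es(A+B+D\varphi+D\psi)-\es(A+D\varphi)-\Sigma$, defined on $Q$, satisfies $\|G\|_*\le\eps$.
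\end{lemma}

\begin{proof}
We argue by induction on $i$ for $Y\in K^i_M$. If $i=0$, take $\varphi=\psi=0$. Now let $Y=\theta Y_1+(1-\theta)Y_2$, where $0<\theta<1$, the lemma holds for $Y_1$ and $Y_2$, and
\[
Y_1-Y_2=(a\odot\xi,\,b\odot\xi,\,X),\qquad a,b\perp\xi,\qquad X\xi=\alpha\xi.
\]
Choose a smooth $1$-periodic function $h$ with $-\theta\le h''\le1-\theta$, such that $h''$ takes one of the two extreme values outside two short intervals per period. Choose $\gamma\in C_c^\infty(Q;[0,1])$ equal to $1$ on an open set of nearly full measure in $Q$. For large $j$ put
\[
\varphi_0=j^{-2}\diver\big(\gamma\,h(j\xi\cdot x)(a\otimes\xi-\xi\otimes a)\big),
\]
and define $\psi_0$ in the same way with $b$. These fields are solenoidal, and they are $O(1/j)$ together with their time derivatives. With $g=\gamma\,h''(j\xi\cdot x)$ we have
\[
Y+(D\varphi_0,D\psi_0,gX)=Y+g\,(Y_1-Y_2)+O(1/j).
\]
This state is $O(1/j)$-close to the segment $[Y_1,Y_2]$. It equals $Y_1$ and $Y_2$ on disjoint open sets $Q_1$ and $Q_2$. The rest $Q_0=Q\setminus(Q_1\cup Q_2)$ has arbitrarily small measure, if $h$ and $\gamma$ are chosen suitably and $j$ is large.

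Since $(X-\alpha I)\xi=0$, every $\zeta\in V$ satisfies
\[
\io gX:\nabla\zeta=\io g\,(X-\alpha I):\nabla\zeta=-\io h''(j\xi\cdot x)\,\zeta\cdot(X-\alpha I)\nabla\gamma.
\]
One more integration by parts gives $\|gX\|_*=O(1/j)$.

Apply the induction hypothesis to $Y_k$ on $Q_k$, $k=1,2$, with $\eps/3$, to obtain $\varphi_k,\psi_k,G_k$. Put $\varphi=\varphi_0+\varphi_1+\varphi_2$ and $\psi=\psi_0+\psi_1+\psi_2$. Then $G-gX-G_1-G_2$ vanishes outside $Q_0$ and is bounded in terms of $M,Y_1,Y_2$ alone. The claim follows.
\end{proof}

\subsection{Patterns}

To find states in $K_M$ we prescribe the oscillations of $A$ and determine those of $B$ by minimization. A \emph{pattern} is a finite binary tree with a \emph{mean} $A\in\M$ and an \emph{energy} $E:\M\to[0,\infty)$, built by two rules.
\begin{itemize}
\item The \emph{pure phase} $A$ is a pattern with mean $A$ and energy $E_A$.
\item Two patterns with means $A',A''$ and energies $E',E''$ can be \emph{laminated with normal $\xi$} if $A'-A''\in\M_\xi$. The result has mean $\frac12(A'+A'')$ and energy
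\begin{equation}\label{inf}
E(B)=\min_{X\in\M_\xi}\tfrac12\big[E'(B+X)+E''(B-X)\big].
\end{equation}
\end{itemize}
We only use trees of depth at most $5$. Their leaves are the \emph{phases} $A_i$, and they carry weights $\theta_i\ge2^{-5}$. A \emph{splitting} of $B$ is a family $(B_i)$ of values on the leaves. It is obtained by starting with $B$ at the root and, at every node, adding and subtracting an element of the space $\M_\xi$ of that node. Then
\[
E(B)=\min\Big\{\sum_i\theta_iE_{A_i}(B_i):(B_i)\text{ is a splitting of }B\Big\}.
\]

\begin{lemma}\label{pattern}
The energy $E$ of a pattern with mean $A$ is convex and differentiable, and
\begin{equation}\label{grad}
|B|\,|\nabla E(B)|\le\max\{E(B'):|B'|\le2|B|\}.
\end{equation}
If $\Lambda\ge1$ bounds $|B|$ and all $|A_i|$, then $(A,B,\nabla E(B))\in K_{c\Lambda}$ with $c=c(p)$.
\end{lemma}

\begin{proof}
Convexity and coercivity are preserved by \eqref{inf}. Suppose that $E'$ and $E''$ are differentiable, and let $X$ be a minimizer in \eqref{inf}. The function $\frac12[E'(\cdot+X)+E''(\cdot-X)]$ touches the convex function $E$ from above at $B$. Hence $E$ is differentiable, and by the minimality of $X$,
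\[
\nabla E(B)=\tfrac12\big[\nabla E'(B+X)+\nabla E''(B-X)\big],\qquad\nabla E'(B+X)-\nabla E''(B-X)\in\M_\xi^\perp.
\]
So $(A,B,\nabla E(B))$ is the midpoint of two compatible states belonging to the two subtrees. At the leaves we arrive at the states $(A_i,B_i,\nabla E_{A_i}(B_i))$ of an optimal splitting. Comparison with the constant splitting gives $E_{A_i}(B_i)\le2^5\max_kE_{A_k}(B)\le c\Lambda^p$. By \eqref{equiv} we get $|B_i|<c\Lambda$, so these states lie in $K^0_{c\Lambda}$. Finally, \eqref{grad} holds for every non-negative convex function.
\end{proof}

\subsection{Soft patterns}

The next two lemmas are the core of the paper.

\begin{lemma}\label{soft3}
Let $d=3$. Every $A\in\M$ is the mean of a pattern with $|A_i|\le c|A|$ and
\[
E(B)\le\Phi(cB)\qquad\text{for all }B\in\M,
\]
where $c$ is an absolute constant.
\end{lemma}

\begin{proof}
For a pattern, let $Z$ be the space of all $B$ having a splitting with $B_i=0$ whenever $A_i\ne0$. The pure phase $0$ has $Z=\M$, and the other pure phases have $Z=\{0\}$. Lamination with normal $\xi$ gives
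\[
Z=\big\{\tfrac12(B'+B''):B'\in Z',\ B''\in Z'',\ B'-B''\in\M_\xi\big\}.
\]
Multiplying all phases by a non-zero number does not change $Z$. We construct a pattern with $Z=\M$. Write $e_{ik}=e_i\odot e_k$ and $\xi_\pm=(e_2\pm e_3)/\sqrt2$.

\emph{Step 1.} Laminate the phases $0$ and $2(e_{12}\pm e_{13})\in\M_{\xi_\pm}$ with normal $\xi_\pm$. This gives two patterns with means $e_{12}\pm e_{13}$ and
\[
Z=\M_{\xi_\pm}=\operatorname{span}\{e_{12}\pm e_{13},\ e_{22}-e_{33}\}.
\]

\emph{Step 2.} The two means differ by an element of $\M_{e_1}=\operatorname{span}\{e_{12},e_{13}\}$. Lamination with normal $e_1$ gives a pattern with mean $e_{12}$ and
\[
Z=\operatorname{span}\{e_{12},\ e_{13},\ e_{22}-e_{33}\}.
\]

\emph{Step 3.} Double all phases, and laminate with the pure phase $0$ using the normal $e_2$. The mean is again $e_{12}$. The space $\M_{e_2}=\operatorname{span}\{e_{12},e_{23}\}$ is added to $Z$, so that
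\[
Z=\{B\in\M:B_{11}=0\}.
\]

\emph{Step 4.} Exchanging $e_1$ and $e_2$ gives a second pattern with mean $e_{12}$, for which $Z=\{B_{22}=0\}$. As the means agree, the two patterns can be laminated with any normal. We take $\xi=(1,1,1)/\sqrt3$. For $X=a\odot\xi$ with $a_1+a_2+a_3=0$, the entries $X_{11}$ and $X_{22}$ can be prescribed freely. Given $B$, choose $X_{11}=-B_{11}$ and $X_{22}=B_{22}$. This shows that $Z=\M$.

\emph{Step 5.} By rotation and scaling, every element of every $\M_\xi$ is the mean of a pattern with $Z=\M$. An arbitrary $A\in\M$ has zero diagonal in some orthonormal basis. In this basis $A=\alpha_1e_{12}+\alpha_2e_{13}+\alpha_3e_{23}$ is the midpoint of
\[
\alpha_1e_{12}+2\alpha_2e_{13}\in\M_{e_1}\qquad\text{and}\qquad\alpha_1e_{12}+2\alpha_3e_{23}\in\M_{e_2}.
\]
These differ by an element of $\M_{e_3}$. A fifth lamination gives a pattern with mean $A$ and $Z=\M$.

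In the fixed pattern of Step 4 the splitting can be chosen linearly in $B$, and in Step 5 we take $X=0$. Hence $|B_i|\le c|B|$. Since $E_{A_i}(0)=0$ and $E_0=\Phi$, the energy estimate follows.
\end{proof}

\begin{lemma}\label{soft2}
Let $d=2$, $\delta=0$, $p>2$ and $0<h\le1$. Every $A\in\M$ is the mean of a pattern with $|A_i|\le3|A|$ and
\[
E(B)\le c\,(h^2+h^{p-4})|A|^{p-2}|B|^2+c\,h^{-p}|B|^p\qquad\text{for all }B\in\M,
\]
where $c=c(p)$.
\end{lemma}

\begin{proof}
We may assume that $A\neq0$. The space $\M$ is a plane, and each of its lines through the origin is of the form $\M_\xi$. Let $A^\perp\in\M$ be orthogonal to $A$ and of the same length, and put $N_\pm=A\mp hA^\perp$. Laminate the small phase $\pm hA^\perp$ with the large phase $2A\mp hA^\perp$, using $\M_\xi=\R N_\pm$. Both resulting patterns have mean $A$. Laminate them with each other, using $\M_\xi=\R A$.

Let $B=\alpha A+\beta A^\perp$. At the root we split $B$ into
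\[
B\mp\frac\beta hA=\Big(\alpha\mp\frac\beta h\Big)N_\pm\pm\alpha hA^\perp.
\]
At the next level we assign $\pm\alpha hA^\perp$ to the large phase and $2(\alpha\mp\beta/h)N_\pm\pm\alpha hA^\perp$ to the small phase. Thus $|B_i|\le h|B|$ in the large phases, and $|B_i|\le5|B|/h$ in the small phases, where $|A_i|=h|A|$. The claim follows from the bound $E_{A_i}(B_i)\le c(|A_i|^{p-2}|B_i|^2+|B_i|^p)$.
\end{proof}

\subsection{Prescribing the viscosity}

Soft patterns make $\Sigma$ small but give no control of its direction. We correct this with the help of an open set of attainable stresses.

\begin{lemma}\label{open}
Let $p\ne2$. There are positive constants $c,\kappa,\eta$ and $L\ge1$, depending only on $p$ and $d$, such that for $|B|\le1$ and $\Lambda\ge L(1+|A|)$,
\[
|\Sigma-\kappa\Lambda^{p-2}B|\le\eta\Lambda^{p-2}|B|\quad\Longrightarrow\quad(A,B,\Sigma)\in K_{c\Lambda}.
\]
\end{lemma}

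\begin{proof}
We may assume that $B\ne0$. For $R\in SO(d)$ and $s\in[1,2]$ put
\[
G_R=\sqrt2\,Re_1\odot Re_2,\qquad\mathcal C_{s,R}B=s^{p-2}\big(B+(p-2)(G_R:B)G_R\big).
\]
The map $\mathcal C_{s,R}$ is the Hessian of $\frac1p|\cdot|^p$ at $\pm sG_R$, and it is uniformly positive definite. Since $SO(d)$ acts irreducibly on $\M$, the average of $\mathcal C_{s,R}$ over $s$ and $R$ equals $\kappa I$ for some $\kappa>0$.

We claim that for unit matrices $B,X\in\M$ the function $(s,R)\mapsto\mathcal C_{s,R}B:X$ is not constant. Otherwise it would vanish, because $p\neq2$. Averaging would give $B:X=0$, and hence $(G_R:B)(G_R:X)=0$ for all $R$. This is impossible, as both factors are non-trivial analytic functions on the connected group $SO(d)$. So the maximum exceeds the average. By compactness there is $\eta>0$ with
\begin{equation}\label{supp}
\max_{s,R}\ \mathcal C_{s,R}B:X\ge\kappa B:X+3\eta|B|\qquad\text{for all }B\in\M,\ |X|=1.
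\end{equation}

Now laminate the phases $A\pm s\Lambda G_R$ with normal $Re_2$. Below, $o(1)$ refers to $L\to\infty$ and is uniform in all other parameters. For $|B'|\le2|B|$ we have
\[
\Lambda^{2-p}\nabla^2\Phi(A\pm s\Lambda G_R+B')=\mathcal C_{s,R}+o(1).
\]
For $|X|\le|B|$, the expression minimized in \eqref{inf} is therefore
\[
\tfrac12\Lambda^{p-2}\big(\mathcal C_{s,R}B:B+\mathcal C_{s,R}X:X+o(1)|B|^2\big).
\]
By convexity, the minimizer satisfies $|X|=o(1)|B|$. Hence $\nabla E(B)=\Lambda^{p-2}(\mathcal C_{s,R}B+o(1)|B|)$. Fix $L$ so large that this $o(1)$ is at most $\eta$.

By Lemma~\ref{pattern} and \eqref{supp}, the closure of the convex set $\{\Sigma:(A,B,\Sigma)\in K_{c\Lambda}\}$ contains the ball of radius $2\eta\Lambda^{p-2}|B|$ around $\kappa\Lambda^{p-2}B$. The set itself then contains the interior of this ball.
\end{proof}

\begin{proposition}\label{visc}
There are positive constants $c,\kappa,\vartheta$ and $L\ge1$, depending only on $p$ and $d$, with the following property. Let $|B|\le1$, $\Lambda\ge L(1+|A|)$ and $\mu>0$. Then $(A,B,\mu B)\in K_{c\Lambda}$ in each of these cases:
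\begin{enumerate}
\item[(i)] $p<2$ and $\mu=\kappa\Lambda^{p-2}$;
\item[(ii)] $\delta=1$, $d=3$, $p>2$ and $c\le\mu\le\kappa\Lambda^{p-2}$;
\item[(iii)] $\delta,d,p$ are as in Theorem~\ref{thm:non2}, and $c\,(1+|A|)^{p-2}|B|^\vartheta\le\mu\le\kappa\Lambda^{p-2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Case (i) is contained in Lemma~\ref{open}. In the other cases let $B\neq0$. By Lemma~\ref{pattern}, the soft patterns provide a state $(A,B,\Sigma_0)\in K_{c\Lambda}$ with $|\Sigma_0|\le\mu_0|B|$, where $\mu_0$ is as follows. For $d=3$, Lemma~\ref{soft3} gives $\mu_0=c_0(\delta+|B|)^{p-2}$. For $d=2$ and $p>4$, put $\sigma=\min\{2,p-4\}$ and use Lemma~\ref{soft2} with $h=|B|^{(p-2)/(p+\sigma)}$. This gives
\[
\mu_0=c_0(1+|A|)^{p-2}|B|^{\sigma(p-2)/(p+\sigma)}.
\]
For suitable $c$ and $\vartheta$, the hypotheses thus imply $\mu\ge\kappa\mu_0/\eta$.

Let $\theta=\mu/(\kappa\Lambda^{p-2})\in(0,1]$, and define $\Sigma_1$ by $\mu B=\theta\Sigma_1+(1-\theta)\Sigma_0$. Then
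\[
|\Sigma_1-\kappa\Lambda^{p-2}B|\le\theta^{-1}\mu_0|B|\le\eta\Lambda^{p-2}|B|.
\]
Lemma~\ref{open} and Observation~\ref{convex} finish the proof.
\end{proof}

\section{Comparison with the whole space}\label{sec:comp}

We now solve the equation obtained from \eqref{diff} when the bracket is a Newtonian stress. The time variable is called $\tau$ in this section, since it will be reparametrized later. For a solenoidal field $U\in C_c^\infty(\R^d)$ let
\[
v(\tau,x)=\tau^{-1/2}U(x/\sqrt\tau).
\]
For small $\tau$ this field is supported in $\Omega$. The equation for $w$ is
\begin{equation}\label{lin}
\io\partial_\tau w\cdot\zeta+\big(2m\,Dw-v\otimes w-w\otimes v\big):D\zeta=0.
\end{equation}
Here $w(\tau)$ and $\zeta$ are solenoidal $W^{1,2}$ fields with the boundary values prescribed in $V$.

Shear thinning fluids will require a variable coefficient $m$. We call a smooth function $m(\tau,x)\ge1$ \emph{admissible} if $|\partial_\tau^j\nabla^km|\le C_{jk}\tau^{-1-2j-2k}$ for all $j,k\ge0$, and if for every $R$ we have $m=1$ on $\{|x|\le R\sqrt\tau\}$ for all small $\tau$. From any positive initial time, \eqref{lin} is uniquely solvable in the energy class, and
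\begin{equation}\label{linenergy}
\frac12\frac{d}{d\tau}\|w\|_2^2+2\io m|Dw|^2\le\frac{\|\nabla U\|_\infty}\tau\|w\|_2^2.
\end{equation}

\begin{proposition}\label{linear}
For every $N\ge1$ there is a profile $U$ with the following property. For each admissible $m$ there are $\tau_0>0$ and a solution $w\in C^\infty((0,\tau_0]\times\overline\Omega)$ of \eqref{lin} such that
\[
w(\tau)\neq0\quad\text{and}\quad\|w(\tau)\|_{C^1}+\|\partial_\tau w(\tau)\|_\infty\le C\tau^N\qquad\text{for all }\tau\in(0,\tau_0].
\]
\end{proposition}

For $d=3$, $m=1$ and no-slip, the instability was transferred to bounded domains in \cite{ABC2}. We use a softer argument which covers all our cases.

Let $X$ be the space of solenoidal fields in $L^2(\R^d)$. The dilations $(\mathcal D_sf)(y)=s^{d/4}f(\sqrt s\,y)$ are isometries of $X$. Extending by zero, we regard $H$ and $X_s=\mathcal D_sH$ as subspaces of $X$.

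Consider first \eqref{lin} in $\R^d$ with $m=1$, and define $\T:X\to X$ by $\T w(1)=\mathcal D_2w(2)$. By scale invariance, $\T^lw(1)=\mathcal D_{2^l}w(2^l)$. For \eqref{lin} in $\Omega$ and a fixed integer $l\ge1$, define $\T_s:X_s\to X_{2^ls}$ by
\[
\T_s\,\mathcal D_sw(s)=\mathcal D_{2^ls}\,w(2^ls).
\]
A hat denotes the same operators for $U=0$. These are contractions.

\begin{lemma}\label{compare}
The operator $\T-\hat\T$ is compact. Moreover, for every $l$ there is $s_0>0$ such that $\|\T_sf-\T^lf\|_2\le3\|f\|_2$ for all $s\le s_0$ and $f\in X_s$.
\end{lemma}

\begin{proof}
Let $s_j\to0$ and $f_j\in X_{s_j}$ with $f_j\rightharpoonup f$ in $X$. We show that
\begin{equation}\label{strong}
(\T_{s_j}-\hat\T_{s_j})f_j\to(\T^l-\hat\T^l)f\qquad\text{strongly in }X.
\end{equation}
After rescaling, we have solutions $w_j$ of \eqref{lin} on $[1,2^l]\times s_j^{-1/2}\Omega$ with initial values $f_j$. The field $v$ is unchanged. The coefficients $m_j\ge1$ equal $1$ on any given ball if $j$ is large.

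By \eqref{linenergy} and Korn's inequality, $w_j$ is bounded in $L^\infty L^2$ and in $L^2W^{1,2}_{\mathrm{loc}}$, and $Dw_j$ is bounded in $L^2$. For solenoidal $\zeta\in C_c^\infty(\R^d)$, the functions $\tau\mapsto\int w_j\cdot\zeta$ are equicontinuous. Hence $w_j$ converges in $C_w([1,2^l];X)$, and strongly in $L^2L^2_{\mathrm{loc}}$, to the unique whole space solution $w$ with initial value $f$. As $v$ has compact support,
\[
G_j=v\otimes w_j+w_j\otimes v\to G=v\otimes w+w\otimes v\qquad\text{in }L^2([1,2^l]\times\R^d).
\]
Let $z_j$ be the difference between $w_j$ and the solution with $U=0$ and the same initial value. Define $z$ likewise. Then $z_j\to z$ in the same sense, and the energy identities give
\[
\tfrac12\|z_j(2^l)\|_2^2+2\iint m_j|Dz_j|^2=\iint G_j:Dz_j\ \to\ \iint G:Dz=\tfrac12\|z(2^l)\|_2^2+2\iint|Dz|^2.
\]
By lower semicontinuity of the dissipation, $z_j(2^l)\to z(2^l)$ strongly. This is \eqref{strong}.

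The same argument with all domains equal to $\R^d$ shows that $\T^l-\hat\T^l$ is compact for every $l$. Together with \eqref{strong}, this implies that $(\T_s-\hat\T_s)-(\T^l-\hat\T^l)$ tends to zero in operator norm on $X_s$ as $s\to0$. Since $\|\hat\T_s\|\le1$ and $\|\hat\T^l\|\le1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{linear}]
Take $U,a,W$ from Lemma~\ref{profile} with $\re a\ge N+N_0+1$, where $N_0\ge0$ is the absolute constant from Step 3.

\emph{Step 1: an invariant cone.} The field $\tau^aW(x/\sqrt\tau)$ solves the whole space problem, so $\T W=2^{a+d/4}W$. Thus the spectral radius $\varrho$ of $\T$ is at least $2^{\re a}$. The operator $\T$ is a compact perturbation of a contraction. Hence its spectrum outside the closed unit disc consists of isolated eigenvalues of finite multiplicity.

Let $\Pi_+$ be the spectral projection for the eigenvalues of modulus $\varrho$. It is real and has finite rank. Let $\Pi_-=I-\Pi_+$ and $c=\max\|\Pi_\pm\|$. Choose $\varrho_1\in(\varrho/2,\varrho)$ larger than the spectral radius of $\T\Pi_-$. Then fix $l$ so large that for all $f\in X$,
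\[
\|\T^l\Pi_+f\|\ge(\varrho_1^l+12c)\|\Pi_+f\|,\qquad\|\T^l\Pi_-f\|\le\varrho_1^l\|\Pi_-f\|.
\]
Let $\tau_0$ be the number $s_0$ of Lemma~\ref{compare}, and let $\mathcal C=\{f\in X:\|\Pi_-f\|\le\|\Pi_+f\|\}$. For $s\le\tau_0$ and $f\in\mathcal C\cap X_s$ we have $\|f\|\le2\|\Pi_+f\|$. Therefore
\begin{equation}\label{cone}
\|\Pi_+\T_sf\|\ge(\varrho_1^l+6c)\|\Pi_+f\|\ge\|\Pi_-\T_sf\|.
\end{equation}

\emph{Step 2: a solution starting from zero.} The cone $\mathcal C$ has interior points, so it contains a compactly supported field $f\ne0$. Let $\tau_k=2^{-lk}\tau_0$. For large $j$, let $w_j$ solve \eqref{lin} on $[\tau_j,\tau_0]$ with $\mathcal D_{\tau_j}w_j(\tau_j)$ equal to a multiple of $f$. By \eqref{cone} we can normalize it so that $\|\Pi_+\mathcal D_{\tau_0}w_j(\tau_0)\|=1$. Then $\|w_j(\tau_k)\|_2\le2\varrho_1^{-lk}$ for $0\le k\le j$. By \eqref{linenergy},
\[
\|w_j(\tau)\|_2\le C\tau^{\re a-1}\qquad\text{on }[\tau_j,\tau_0].
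\]
A subsequence converges to a solution $w$ on $(0,\tau_0]$ with the same bound, and $w_j(\tau_0)\rightharpoonup w(\tau_0)$. Since $\Pi_+$ has finite rank, $w(\tau_0)\ne0$. By forward uniqueness, $w(\tau)\neq0$ for all $\tau$.

\emph{Step 3: regularity.} The coefficients are smooth for $\tau>0$, so $w$ is smooth there. We only have to keep track of the constants in the usual proof. On $[\tau/2,\tau]$, the derivatives of $m$ and $v$ are bounded by constants times negative powers of $\tau$. The exponents of these powers do not depend on $m$ or $U$.

Differentiate \eqref{lin} in time and use energy estimates with cut-off functions in time. This bounds $\partial_\tau^jw(\tau)$, $j\le2$, in $W^{1,2}$ by such a power times $\sup_{[\tau/2,\tau]}\|w\|_2$. For a fixed time, an equation $-\diver(2mDw)+\nabla q=g$ can be written as
\[
-\Delta w+\nabla\frac qm=\frac{g+2Dw\,\nabla m}m+q\nabla\frac1m,\qquad\|q\|_2\le C\big(\|g\|_2+\|mDw\|_2\big).
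\]
Apply the $W^{k,2}$ estimates for the stationary Stokes system (see \cite{Lad}, and \cite{SS} for slip) to $w$ and to $\partial_\tau w$. After finitely many steps we obtain
\[
\|w(\tau)\|_{W^{3,2}}+\|\partial_\tau w(\tau)\|_{W^{2,2}}\le C\tau^{-N_0}\sup_{[\tau/2,\tau]}\|w\|_2,
\]
where $C$ depends on $U$, $m$ and $\Omega$, but $N_0$ does not. Sobolev's embedding completes the proof.
\end{proof}

\section{Non-uniqueness and uniqueness}\label{sec:fin}

\subsection{Rescaling of time}\label{ssec:scale}

Assume the hypotheses of Theorem~\ref{thm:non1} or Theorem~\ref{thm:non2}. Let $v,m,w$ be as in Proposition~\ref{linear}, and let $\tau=\tau(t)$ be increasing with $\tau(0+)=0$. Put
\[
\bar v=\tau'\,v(\tau,\cdot),\qquad\bar w=w(\tau,\cdot),\qquad\bar u=\bar v-\tfrac12\bar w,\qquad\mu=2\tau'\,m(\tau,\cdot),\qquad\lambda=\tau'/\tau.
\]
Then \eqref{lin} becomes
\begin{equation}\label{macro}
\io\partial_t\bar w\cdot\zeta+\big(\mu D\bar w-(\bar u+\bar w)\otimes(\bar u+\bar w)+\bar u\otimes\bar u\big):\nabla\zeta=0\qquad\text{for }\zeta\in V.
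\end{equation}
All our choices of $\tau$ satisfy $\tau'\le C$ and $|\lambda'|\le C\lambda^2$. Hence $\bar v(t)$ is supported in $\{|x|\le C_U\sqrt\tau\}$ and
\begin{equation}\label{vbounds}
|\nabla\bar v|\le C_U\lambda,\qquad|\bar v|^2+|x||\partial_t\bar v|\le C\lambda\tau',\qquad\|\bar v\|_2^2\le C\lambda^2\tau^{1+d/2},
\end{equation}
where $C_U$ depends only on $U$. We always take $T\le1$ so small that $|D\bar w|\le1$ in $Q_T$.

We now choose $N$, $\tau$, $m$ and a continuous function $\Lambda\ge1$ on $(0,T]\times\overline\Omega$ such that
\begin{equation}\label{sub}
\bar Y=(D\bar u,D\bar w,\mu D\bar w)\in K_{c\Lambda}\qquad\text{at every point,}
\end{equation}
and
\begin{equation}\label{cost}
\Lambda\in L^p(Q_T),\qquad|\bar v|^2+|x||\partial_t\bar v|\in L^{p'}(Q_T),\qquad\lim_{t\to0}\|\bar v(t)\|_2=0.
\end{equation}
The constants $c,\kappa,\vartheta,L$ are those of Proposition~\ref{visc}.

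\medskip
\emph{The shear thinning case $p<2$.} Take $N=1$, which fixes $U$, and put $L_1=2L(1+C_U)$. Let $0\le\gamma\le1$ be smooth, with $\gamma(y)=1$ for $|y|\le1$ and $\gamma(y)=0$ for $|y|\ge2$. Define
\[
\Lambda=L_1\Big(1+\big(\tfrac1t-1\big)\gamma(x/\sqrt t)\Big),\qquad2\tau'=\kappa\,(L_1/t)^{p-2},\qquad m=\big(t+(1-t)\gamma(x/\sqrt t)\big)^{p-2}.
\]
Then $\tau$ is a multiple of $t^{3-p}$, so $\lambda=(3-p)/t$ and $\tau/t\to0$. It follows that $m$, as a function of $(\tau,x)$, is admissible. For small $T$ the field $\bar v$ is supported in $\{|x|\le\sqrt t\}$. Hence $\Lambda\ge L(1+|D\bar u|)$. Since $\mu=\kappa\Lambda^{p-2}$, Proposition~\ref{visc}(i) gives \eqref{sub}. Finally, $\lambda\tau'\le Ct^{1-p}$, so \eqref{cost} follows from \eqref{vbounds} and
\begin{equation}\label{lady}
\int_0^Tt^{-p+d/2}\,dt<\infty\qquad\text{for }p<\frac{d+2}2.
\end{equation}

\medskip
\emph{The non-degenerate case $d=3$, $2\le p<\frac52$.} Take $N=1$, $m=1$ and $\tau=\mu t/2$, with the constant $\mu=c$ if $p>2$ and $\mu=1$ if $p=2$. Put $\Lambda=L_1(1+|D\bar u|)$ with a large constant $L_1$. For $p>2$, \eqref{sub} follows from Proposition~\ref{visc}(ii). For $p=2$ it is trivial, with $c=1$. We have $\lambda=1/t$ and $\lambda\tau'\le Ct^{1-p}$. Again \eqref{cost} follows from \eqref{vbounds} and \eqref{lady}.

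\medskip
\emph{The degenerate case of Theorem~\ref{thm:non2}.} Take $N\ge\max\{1,2/\vartheta\}$, $m=1$, $\tau=\exp(-t^{-1/\eps})$ and $\Lambda=L(1+|D\bar u|)$. Then $\lambda=\eps^{-1}|\log\tau|^{1+\eps}$ and $\mu=2\lambda\tau\to0$ as $t\to0$. For small $T$ we obtain
\[
c\,(1+|D\bar u|)^{p-2}|D\bar w|^\vartheta\le C\lambda^{p-2}\tau^2\le\mu\le\kappa\Lambda^{p-2}.
\]
So Proposition~\ref{visc}(iii) gives \eqref{sub}. On the support of $\bar v$ we have $|\log\tau|\le C(1+|\log|x||)$. Hence \eqref{vbounds} yields \eqref{cost}, and more precisely
\begin{equation}\label{logcost}
\Lambda\le C\big(1+|\log|x||\big)^{1+\eps},\qquad|\bar v|^2+|x||\partial_t\bar v|\le C.
\end{equation}

\subsection{Construction of the two solutions}

\begin{proof}[Proof of Theorems~\ref{thm:non1} and~\ref{thm:non2}]
We use the fields of Subsection~\ref{ssec:scale}. For $k\ge0$ let $t_k=2^{-k}T$ and $I_k=(t_{k+1},t_k)$. The numbers $\eps_k\in(0,2^{-k}]$ will be chosen in Step 3. No constant below depends on them.

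\emph{Step 1: inserting the fine structure.} The functions $\bar Y$ and $\Lambda$ are uniformly continuous on $I_k\times\Omega$. Up to a null set, divide $I_k\times\Omega$ into finitely many small open sets. In each of them, freeze $\bar Y$ and $\Lambda$ at one point and apply Lemma~\ref{waves}, which is possible by \eqref{sub}. Adding the resulting fields, we get solenoidal $\varphi,\psi$ whose restrictions belong to $C_c^\infty(I_k\times\Omega)$ for every $k$. Put
\[
u=\bar u+\varphi,\qquad\tilde u=\bar u+\bar w+\varphi+\psi.
\]
The map $\es$ is uniformly continuous on bounded sets. So if the partitions are fine enough, and the lemma is then applied with small enough tolerances, we have
\begin{equation}\label{fine}
|Du|+|D\tilde u|\le C\Lambda,\qquad|\varphi|+|\psi|+|\partial_t\varphi|+|\partial_t\psi|\le\eps_k\quad\text{in }I_k\times\Omega.
\end{equation}
Moreover, on each $I_k\times\Omega$ the quantities
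\begin{equation}\label{small}
\|\es(D\tilde u)-\es(Du)-\mu D\bar w\|_*,\qquad\|\varphi\|_\infty,\qquad\|\psi\|_\infty,\qquad\|\partial_t\psi\|_\infty
\end{equation}
can be made as small as we wish.

\emph{Step 2: the force and the first solution.} Define
\[
F=\es(Du)-u\otimes u-x\otimes\partial_tu.
\]
The field $\partial_tu$ is solenoidal and tangential to the boundary. Hence $\io x\otimes\partial_tu:\nabla\zeta=-\io\partial_tu\cdot\zeta$, and $u$ solves the equations for $t>0$. By \eqref{fine},
\[
|F|\le C\big(\Lambda^{p-1}+|\bar v|^2+|x||\partial_t\bar v|\big).
\]
With \eqref{cost} and Korn's inequality we get $\|F\|_{L^{p'}(Q_T)}\le C$. In the same way, $u$ and $\tilde u$ are bounded by $C$ in $L^\infty(0,T;H)\cap L^p(0,T;V)$, and both tend to zero in $H$ as $t\to0$. Letting the initial time tend to zero, we see that $u$ is a weak solution with $u_0=0$ which satisfies the energy equality. In the degenerate case, \eqref{logcost} gives \eqref{logbound}.

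Let $r$ be the residual of $\tilde u$ with respect to $F$, as in Lemma~\ref{stab}. Subtracting \eqref{macro}, we find
\[
\langle r,\zeta\rangle=\io\partial_t\psi\cdot\zeta+\big(\es(D\tilde u)-\es(Du)-\mu D\bar w+P\big):\nabla\zeta,
\]
where $|P|\le C(1+|\bar v|)(|\varphi|+|\psi|)$. By \eqref{small}, Step 1 can be carried out so that
\[
\|r\|_{L^{p'}(I_k;V^*)}\le\eps_k\qquad\text{for all }k.
\]

\emph{Step 3: the second solution.} Let $u_j$ be a Leray--Hopf solution on $(t_j,T)$ with force $F$ and $u_j(t_j)=\tilde u(t_j)$. By \eqref{energy}, it is bounded by $C$ in $L^\infty(t_j,T;H)\cap L^p(t_j,T;V)$. Lemma~\ref{stab} and \eqref{fine} give
\[
\sup_{[t_j,T]}\|u_j-\tilde u\|_2^2\le C\sum_{k\ge0}\eps_k\exp\Big(C\int_{t_{k+1}}^T\|\Lambda(t)\|_\infty\,dt\Big).
\]
The exponential factors are finite and independent of the $\eps_k$. So is the number $b=\|\bar w(T)\|_2>0$. We choose the $\eps_k$ so that the right hand side is at most $b^2/4$.

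Apply Theorem~\ref{exist}(b) on each interval $(t_k,T)$ and pass to a diagonal subsequence. The limit $u'\in L^\infty(0,T;H)\cap L^p(0,T;V)$ is a weak solution on each $(t_k,T)$. We have $\tilde u(t_j)\to0$ in $H$ and $F\in L^{p'}(Q_T)$. Hence the energy inequalities of the $u_j$ and Fatou's lemma yield \eqref{energy} for $u'$ with $u_0=0$. In particular, $u'(t)\to0$ in $H$ as $t\to0$. Thus $u'$ is a Leray--Hopf solution on $(0,T)$ with the same data as $u$.

Finally, $\tilde u(T)-u(T)=\bar w(T)$ and $\|u'(T)-\tilde u(T)\|_2\le b/2$. Therefore $\|u'(T)-u(T)\|_2\ge b/2$.
\end{proof}

\subsection{The planar cancellation}

The point of the next inequality is that $Dw$ appears only in a product with $Du$.

\begin{lemma}\label{cancel}
Let $d=2$, $p>2$ and $u,w\in V$. There is $\chi\in W^{1,2}_0(\Omega)$ with $\|\chi\|_{W^{1,2}}\le C\|w\|_2$ and
\[
\Big|\io w\otimes w:Du\Big|\le\io|\chi|\,|Du|\,|Dw|+C\|\nabla u\|_2\|w\|_2^2,
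\]
where $C$ depends only on $\Omega$.
\end{lemma}

\begin{proof}
Since $w$ is solenoidal and tangential, it has a stream function of mean zero. This function equals a constant $c_k$ on the $k$-th component of $\partial\Omega$, and $|c_k|\le C\|w\|_2$. Subtract from it a combination, with coefficients $c_k$, of fixed smooth functions which equal $1$ on one component and $0$ on the others. With $\nabla^\perp=(-\partial_2,\partial_1)$ we obtain
\[
w=\nabla^\perp\chi+h,\qquad\chi\in W^{1,2}_0\cap W^{2,p},\qquad\|\chi\|_{W^{1,2}}+\|h\|_\infty\le C\|w\|_2.
\]
Summing over $i$, we have $w\otimes w:Du=w_i\,(\nabla^\perp\chi+h)\cdot\nabla u_i$. The contribution of $h$ is at most $C\|\nabla u\|_2\|w\|_2^2$. As $\chi w_i\in W^{1,2}_0$, the integral of $\nabla^\perp(\chi w_i)\cdot\nabla u_i$ vanishes. Hence
\[
\io w_i\,\nabla^\perp\chi\cdot\nabla u_i=-\io\chi\,\nabla^\perp w_i\cdot\nabla u_i.
\]
Because $u$ and $w$ are solenoidal,
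\[
\nabla^\perp w_i\cdot\nabla u_i=\partial_1w_1(\partial_2u_1+\partial_1u_2)-\partial_1u_1(\partial_2w_1+\partial_1w_2)=2\big(D_{11}w\,D_{12}u-D_{12}w\,D_{11}u\big).
\]
The modulus of the last expression is at most $|Du||Dw|$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:uni}]
Let $u'$ be a weak solution with the same data, and put $w=u'-u$ and $y=\|w\|_2^2$. In all three cases $p\ge\frac{3d+2}{d+2}\ge2$, so $w$ is an admissible test function. By \eqref{equiv},
\begin{equation}\label{gron}
\frac12y'+c\io(\delta+|Du|)^{p-2}|Dw|^2\le\Big|\io w\otimes w:Du\Big|,\qquad y(0)=0.
\end{equation}

(a) The case $p=2$ is contained in (b), since $\es$ then does not depend on $\delta$. Let $2<p\le4$. By the inequalities of Young and H\"older,
\begin{align*}
\io|\chi||Du||Dw|&\le c\io|Du|^{p-2}|Dw|^2+C\io|Du|^{4-p}\chi^2\\
&\le c\io|Du|^{p-2}|Dw|^2+C\|Du\|_p^{4-p}\|\chi\|_{p/(p-2)}^2.
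\end{align*}
Lemma~\ref{cancel} and Sobolev's embedding give $y'\le C(\|Du\|_p^{4-p}+\|\nabla u\|_2)\,y$. The coefficient is integrable in time, so $y=0$.

(b) The right hand side of \eqref{gron} is at most $C\|Du\|_p\|w\|_2^{2-d/p}\|w\|_{W^{1,2}}^{d/p}$. The inequalities of Korn and Young give $y'\le C(1+\|Du\|_p^{2p/(2p-d)})\,y$. Since $2p/(2p-d)\le p$, we conclude that $y=0$.

(c) By the John--Nirenberg inequality, $\|Du(t)\|_q\le Cq$ for all $q>3$. Moreover, $w\in L^3(Q_T)$. By interpolation, $y'\le Cq\,y^{1-3/q}\|w\|_3^{6/q}$. Hence
\[
y(t)\le\Big(3C\int_0^t(1+\|w\|_3)^{6/q}\Big)^{q/3}.
\]
Letting $q\to\infty$, we get $y(t)=0$ for $3Ct<1$. Repeating the argument finitely many times covers $[0,T]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollaries~\ref{cor1} and~\ref{cor2}]
The two conditions in Theorem~\ref{thm:main} are sufficient by Theorem~\ref{thm:uni}(a),(b). Suppose that neither holds. If $\delta=1$, or if $\delta=0$ and $p\le2$, then $p<\frac{d+2}2$ and Theorem~\ref{thm:non1} applies. Otherwise Theorem~\ref{thm:non2} applies. In both cases we obtain two solutions on a short interval $(0,T_0)$. Shift them to $(T-T_0,T)$, and extend them and the force by zero to earlier times. This proves Theorem~\ref{thm:main}. The corollaries are special cases, because for $p\ge\frac{3d+2}{d+2}$ all weak solutions satisfy the energy equality.
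\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} D. Albritton, E. Bru\'e, M. Colombo, Non-uniqueness of Leray solutions of the forced Navier--Stokes equations, \emph{Ann. of Math.} 196 (2022), 415--455.

\bibitem{ABC2} D. Albritton, E. Bru\'e, M. Colombo, Gluing non-unique Navier--Stokes solutions, \emph{Ann. PDE} 9 (2023).

\bibitem{AC} D. Albritton, M. Colombo, Non-uniqueness of Leray solutions to the hypodissipative Navier--Stokes equations in two dimensions, \emph{Comm. Math. Phys.} 402 (2023), 429--446.

\bibitem{BDS} D. Breit, L. Diening, S. Schwarzacher, Solenoidal Lipschitz truncation for parabolic PDEs, \emph{Math. Models Methods Appl. Sci.} 23 (2013), 2671--2700.

\bibitem{BEKP} M. Bul\'\i\v cek, F. Ettwein, P. Kaplick\'y, D. Pra\v z\'ak, On uniqueness and time regularity of flows of power-law like non-Newtonian fluids, \emph{Math. Methods Appl. Sci.} 33 (2010), 1995--2010.

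\bibitem{BGMS} M. Bul\'\i\v cek, P. Gwiazda, J. M\'alek, A. \'Swierczewska-Gwiazda, On unsteady flows of implicitly constituted incompressible fluids, \emph{SIAM J. Math. Anal.} 44 (2012), 2756--2801.

\bibitem{BKP} M. Bul\'\i\v cek, P. Kaplick\'y, D. Pra\v z\'ak, Uniqueness and regularity of flows of non-Newtonian fluids with critical power-law growth, \emph{Math. Models Methods Appl. Sci.} 29 (2019), 1207--1225.

\bibitem{BMS} J. Burczak, S. Modena, L. Sz\'ekelyhidi, Non uniqueness of power-law flows, \emph{Comm. Math. Phys.} 388 (2021), 199--243.

\bibitem{DKS} L. Diening, P. Kaplick\'y, S. Schwarzacher, Campanato estimates for the generalized Stokes system, \emph{Ann. Mat. Pura Appl.} 193 (2014), 1779--1794.

\bibitem{DRW} L. Diening, M. R\r u\v zi\v cka, J. Wolf, Existence of weak solutions for unsteady motions of generalized Newtonian fluids, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 9 (2010), 1--46.

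\bibitem{DM} M. Dolce, G. Mescolini, Self-similar instability and non uniqueness of vanishing viscosity solutions for the forced 2D Euler equations, preprint, 2024.

\bibitem{GS} I. C. Gohberg, E. I. Sigal, An operator generalization of the logarithmic residue theorem and the theorem of Rouch\'e, \emph{Math. USSR-Sb.} 13 (1971), 603--625.

\bibitem{Gol} K. K. Golovkin, Nonuniqueness of the solutions of certain boundary problems for the equations of hydromechanics, \emph{USSR Comput. Math. Math. Phys.} 4 (1964).

\bibitem{JS} H. Jia, V. \v Sver\'ak, Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space?, \emph{J. Funct. Anal.} 268 (2015), 3734--3766.

\bibitem{KR} M. K\v repela, M. R\r u\v zi\v cka, A counterexample related to the regularity of the $p$-Stokes problem, arXiv:1711.07834.

\bibitem{Lad} O. A. Ladyzhenskaya, \emph{The Mathematical Theory of Viscous Incompressible Flow}, 2nd ed., Gordon and Breach, 1969.

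\bibitem{Lio} J.-L. Lions, \emph{Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires}, Dunod, 1969.

\bibitem{MS} V. M\'acha, S. Schwarzacher, Global continuity and BMO estimates for non-Newtonian fluids with perfect slip boundary conditions, arXiv:1710.09426.

\bibitem{MC} G. W. Milton, A. V. Cherkaev, Which elasticity tensors are realizable?, \emph{J. Eng. Mater. Technol.} 117 (1995), 483--493.

\bibitem{MSv} S. M\"uller, V. \v Sver\'ak, Convex integration for Lipschitz mappings and counterexamples to regularity, \emph{Ann. of Math.} 157 (2003), 715--742.

\bibitem{SS} V. A. Solonnikov, V. E. \v S\v cadilov, On a boundary value problem for a stationary system of Navier--Stokes equations, \emph{Proc. Steklov Inst. Math.} 125 (1973), 186--199.

\bibitem{Tar} L. Tartar, Compensated compactness and applications to partial differential equations, in \emph{Nonlinear Analysis and Mechanics: Heriot--Watt Symposium IV}, Pitman, 1979, 136--212.

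\bibitem{Vis} M. Vishik, Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II, arXiv:1805.09426 and arXiv:1805.09440.

\bibitem{Yud} V. I. Yudovich, Non-stationary flows of an ideal incompressible fluid, \emph{Zh. Vychisl. Mat. Mat. Fiz.} 3 (1963), 1032--1066.

\end{thebibliography}

\end{document}
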